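\documentclass{amsart}
\usepackage{amssymb,mathtools}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Abf}{\mathbf{A}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\qq}{\mathbf{q}}
\newcommand{\cc}{\mathbf{c}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\mm}{\boldsymbol{\mu}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\po}{\partial}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Per}{Per}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Fractional $BV$ Regularity for Conservation Laws]
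{Fractional $BV$ Regularity and the Strong Trace Property\\
for Deterministic and Stochastic Conservation Laws}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{scalar conservation law, stochastic partial differential equation,
regularizing effect, fractional bounded variation, strong trace}
\subjclass[2020]{Primary: 35L65, 35B65, 60H15; Secondary: 26B30, 28A75, 35R60}

\begin{abstract}
We prove that, in any space dimension, every bounded entropy solution of a
non-degenerate scalar conservation law is a H\"older continuous function of a
function of bounded variation. This holds up to the boundary, with no initial or
boundary condition, and almost surely in the presence of multiplicative noise.
A regularizing effect of this kind was known only for deterministic equations in
one space dimension. It yields a quantitative and pointwise form of the strong
trace property, continuity of stochastic solutions outside a rectifiable set, and
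a bound on the area of the shocks of a given strength. For smooth fluxes we
also determine exactly when all entropy solutions are uniform limits of functions
of bounded variation.
\end{abstract}

\maketitle

\section{Introduction}\label{S:1}

Let $\cO\subset\R^d$, $d\ge1$, be a bounded Lipschitz domain. This paper is about
the regularity of the bounded entropy solutions of
\begin{equation}\label{e1.1}
du+\nabla\cdot\Abf(u)\,dt=\sum_{k\ge1}g_k(x,u)\,d\beta_k,
\qquad (t,x)\in U:=(0,T)\times\cO .
\end{equation}
After an affine change of the unknown we may suppose that $0\le u\le1$. The flux
$\Abf$ belongs to $C^2([0,1];\R^d)$, the $\beta_k$ are independent Brownian
motions on a stochastic basis $(\Omega,\mathcal F,(\mathcal F_t),\mathbb P)$, and
the $g_k$ are Borel functions with
\begin{equation}\label{e1.2}
G^2(x,\xi):=\sum_{k\ge1}g_k(x,\xi)^2\le D,\qquad x\in\cO,\ \xi\in[0,1].
\end{equation}
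The deterministic equation, $g_k\equiv0$, is included, and the main theorem is
new also in that case.

We write $N=d+1$, $z=(t,x)$ and $\bb(\xi)=(1,\Abf'(\xi))\in\R^N$. The flux is
\emph{non-degenerate} on a closed interval $I\subset[0,1]$ if there are
$\alpha\in(0,1]$ and $C_0\ge1$ such that
\begin{equation}\label{e1.3}
\big|\{\xi\in I:\ |\bb(\xi)\cdot e|\le\theta\}\big|\le C_0\theta^\alpha
\qquad\text{for all }\theta>0,\ e\in\R^N,\ |e|=1 .
\end{equation}
This is the condition of Lions, Perthame and Tadmor \cite{LPT}. The
multidimensional Burgers flux, $\Abf'(\xi)=(\xi,\xi^2,\dots,\xi^d)$, satisfies it
with $\alpha=1/d$.

Under \eqref{e1.3}, Frid, Li, Marroquin, Nariyoshi and Zeng \cite{FLMNZ} solved
the Neumann (zero-flux) problem for \eqref{e1.1}. Their proof uses two separate
effects of the nonlinearity. Existence comes from a gain of fractional Sobolev
regularity. Uniqueness comes from the existence of strong boundary traces, which
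that regularity is too weak to provide, and which is obtained by a blow-up
argument giving no estimate. The deterministic theory is divided in the same way.
Entropy solutions have traces and a rectifiable jump set, as $BV$ functions do,
but they need not be in $BV$, and the spaces to which they are known to belong
do not account for these properties. We prove one estimate which accounts for both
the regularity and the traces.

\subsection{Definitions and Main Theorems}\label{SS:1.1}
For $S\in C^1([0,1])$ let
\[
\qq_S(\xi)=\int_0^\xi S'(\zeta)\,\bb(\zeta)\,d\zeta\in\R^N .
\]
From now on $\nabla$ and $\dv$ act in the variable $z$.

\begin{definition}[Entropy solution]\label{D:1.1}
A predictable function $u:\Omega\times U\to[0,1]$ is an entropy solution of
\eqref{e1.1} if, for each convex $S\in C^2([0,1])$ and each
$0\le\psi\in C_c^\infty(U)$, almost surely
\begin{multline}\label{e1.4}
\int_U\qq_S(u)\cdot\nabla\psi\,dz
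+\sum_{k\ge1}\int_0^T\!\!\int_\cO g_k(x,u)S'(u)\psi\,dx\,d\beta_k\\
+\frac12\int_UG^2(x,u)S''(u)\psi\,dz\ge0 .
\end{multline}
\end{definition}

Nothing is prescribed on $\po U$. The definition therefore covers the solutions
of the Neumann problem constructed in \cite{FLMNZ}, as well as bounded solutions
of the Dirichlet problem and restrictions of bounded solutions of the Cauchy
problem. Our main result is the following.

\begin{theorem}\label{T:1.1}
Assume \eqref{e1.2}, and \eqref{e1.3} with $I=[0,1]$. There exist $p\in(1,\infty)$
and a function $F\in C^{0,1/p}(\R)$, both depending only on $d$ and $\alpha$, with
the following property. If $u$ is an entropy solution of \eqref{e1.1}, then almost
surely there is $w\in BV(\R^N)$, with $|w|\le1$ and $w=0$ outside $U$, such that
\begin{equation}\label{e1.5}
u=F(w)\quad\text{a.e.\ in }U,\qquad |Dw|(\R^N)\le\cK .
\end{equation}
Here $\cK$ is a random variable, and each moment $\bbE\,\cK^q$, $q<\infty$, is
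bounded in terms of $q$, $\Abf$, $D$ and $U$ only. In the deterministic case $\cK$
is a constant depending only on $\Abf$ and $U$.
\end{theorem}

For functions of one variable, the factorization \eqref{e1.5} is equivalent to
finite $p$-variation \cite{CG}. In several variables it is the definition of the
fractional space $BV^{s}$, $s=1/p$, used in \cite{GGJJ}.

To state the consequences, let $u^+(z)$ be the approximate upper limit of $u$ at
$z\in U$, that is, the infimum of the $a$ for which $\{u>a\}$ has density zero at
$z$. Let $u^-=-(-u)^+$. Then $u^-=u=u^+$ a.e. For a function $f$ of one variable,
$V_p(f)$ is the infimum, over all $\tilde f=f$ a.e., of
$\sup\sum_i|\tilde f(s_{i+1})-\tilde f(s_i)|^p$, the supremum being over finite
increasing sequences. As in \cite{FLMNZ}, a \emph{Lipschitz deformation} of
$\po\cO$ is a bi-Lipschitz embedding $\Psi:[0,1]\times\po\cO\to\overline\cO$ with
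$\Psi(0,\cdot)=\mathrm{id}$.

\begin{theorem}\label{T:1.2}
In the setting of Theorem~\ref{T:1.1}, the following hold on a single event of
probability one.
\begin{enumerate}
\item[(i)] For every $\ve\in(0,1)$ there is $v\in BV(U)$ with
\[
\|u-v\|_{L^\infty(U)}\le\ve,\qquad |Dv|(U)\le C\cK\ve^{1-p}.
\]
\item[(ii)] Extend $u$ by zero. For every unit vector $e$ and every $y\in\R^N$,
\[
\int_{e^\perp}V_p\big(s\mapsto u(z+se)\big)\,d\cH^d(z)\le C\cK,\qquad
\|u(\cdot+y)-u\|_{L^p}^p\le C\cK|y| .
\]
\item[(iii)] For $\cH^d$-a.e.\ $z_0\in\po U$, the values $u^+(z)$ and $u^-(z)$
have a common limit $u^\tau(z_0)$ as $z\to z_0$ non-tangentially. For every
Lipschitz deformation $\Psi$,
\begin{equation}\label{e1.6}
\int_0^T\!\!\int_{\po\cO}V_p\big(s\mapsto u(t,\Psi(s,x))\big)\,d\cH^{d-1}(x)\,dt
\le C_\Psi\cK ,
\end{equation}
and $u^\pm(t,\Psi(s,x))\to u^\tau(t,x)$ as $s\to0$, for a.e.\
$(t,x)\in(0,T)\times\po\cO$.
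\item[(iv)] The set $J=\{u^+>u^-\}$ is countably $\cH^d$-rectifiable, $u^+$ is
continuous at every point of $U\setminus J$, and
\begin{equation}\label{e1.7}
\cH^d\big(\{u^+-u^-\ge\ve\}\big)\le C\cK\ve^{-p}\qquad\text{for all }\ve>0 .
\end{equation}
At $\cH^d$-a.e.\ $z\in J$ the functions $u(z+r\,\cdot)$ converge in
$L^1_{\rm loc}$, as $r\to0$, to a planar entropy shock of the deterministic
equation joining $u^-(z)$ and $u^+(z)$.
\end{enumerate}
\end{theorem}

By dominated convergence, (iii) contains the strong trace property in the form
used in \cite{FLMNZ}. It also bounds the number of oscillations of a given size
that $u$ can make on its way to the boundary. For smooth fluxes, the qualitative
version of Theorem~\ref{T:1.1} holds under a condition which is also necessary.

\begin{theorem}\label{T:1.3}
Let $\Abf\in C^{d+1}([0,1];\R^d)$. The following are equivalent.
\begin{enumerate}
\item[(a)] For every $e\in\R^N\setminus\{0\}$, the function
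$\xi\mapsto e\cdot(\xi,\Abf(\xi))$ is constant on no open interval.
\item[(b)] There is a continuous $F:\R\to\R$ such that, for any noise satisfying
\eqref{e1.2}, every entropy solution is almost surely of the form $F(w)$, with
$w\in BV(U)$ and $|w|\le1$.
\item[(c)] Every entropy solution of the deterministic equation is a limit in
$L^\infty(U)$ of functions in $BV(U)$.
\end{enumerate}
When these hold, so do assertions {\rm(iii)} and {\rm(iv)} of
Theorem~\ref{T:1.2}, apart from the bounds \eqref{e1.6} and \eqref{e1.7}.
\end{theorem}

The exponent $p$ given by our proof is large, and we do not determine the best
one. It cannot be $1$, since there is no $BV$ regularizing effect in several space
dimensions \cite{GJ}. In the presence of noise it must exceed $2$, because
solutions independent of $x$ are diffusion processes.

\subsection{Earlier works and overview of the paper}\label{SS:1.2}
In one space dimension, Lax and Ole\u\i nik showed that a uniformly convex flux
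turns bounded data into $BV_{\rm loc}$ solutions. Bourdarias, Gisclon and Junca
\cite{BGJ} obtained the corresponding effect in $BV^s$ for degenerate convex
fluxes. They proposed these spaces because they carry both Sobolev regularity and
traces. Marconi \cite{M1} proved generalized variation estimates for non-convex
fluxes, still for $d=1$. In several dimensions, examples limiting the possible
$BV^s$ regularity are given in \cite{GGJJ}, but we know of no positive result, for
any $s>0$.

For $d\ge2$ the known estimates come from velocity averaging; see
\cite{LPT,TT} and, for stochastic equations, Gess and Hofmanov\'a \cite{GH}. They
take place in Sobolev spaces without traces. Vasseur \cite{Va} proved by blow-up
that strong traces exist nevertheless, and Panov \cite{Pa} treated degenerate
fluxes. B\"urger, Frid and Karlsen \cite{BFK} applied Vasseur's theorem to the
zero-flux problem. De Lellis, Otto and Westdickenberg \cite{DOW} proved the
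rectifiability of the jump set, and Silvestre \cite{Si} proved continuity outside
it. For deterministic equations, the qualitative parts of
Theorem~\ref{T:1.2}\,(iii) and (iv) follow from \cite{Va,DOW,Si}. The first two of
these papers also apply to weak solutions with finite entropy production, whereas
we use the sign of the production.

The kinetic theory of \eqref{e1.1} is due to Debussche and Vovelle \cite{DV}.
Strong lateral traces were obtained in \cite{FLMNZ}, for $C^3$ fluxes satisfying a
qualitative form of \eqref{e1.3}. Strong initial traces were recently obtained,
without non-degeneracy, by Erceg, Karlsen, Konatar and Mitrovi\'c \cite{EKKM}.
Both are results on convergence in $L^1$.

Theorem~\ref{T:1.1} is deduced from the fact that $\{u\le a\}$ and
$\{u\ge a+\ve\}$ can be separated by a set of finite perimeter. To see why, choose
levels $\xi_1<\dots<\xi_N$ between $a$ and $a+\ve$ so that the $\bb(\xi_j)$ form a
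basis. Roughly speaking, the derivative of $\one_{\{u>\xi_j\}}$ along $\bb(\xi_j)$
is a measure. If each of these $N$ measures had a sign, then the nesting of the
level sets would give an open cone of directions along which $u$ cannot fall from
$a+\ve$ to $a$. A Lipschitz graph would then separate the two sets. A stopping time
argument divides space-time into regions where the measures do have a sign, in a
weak sense and at all scales, and Doob's upcrossing inequality bounds the total
perimeter of these regions.

Several ingredients come from earlier work. Section~\ref{S:3} adapts the averaging
argument of \cite{LPT} and Silvestre's De~Giorgi iteration \cite{Si}. Monotonicity
along characteristics was used for blow-up limits in \cite{DOW}, and paths made of
$N$ characteristic segments at nested levels appear in Marconi \cite{M2}. The
stopping time construction is a corona decomposition in the spirit of \cite{DS}.
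Theorem~\ref{T:1.2}\,(i) is modelled on the $\ve$-approximability of bounded
harmonic functions, due to Varopoulos, Garnett and Dahlberg; see \cite{Ga,Da,HMM}.

In Section~\ref{S:2} we reduce the problem to a deterministic one. In
Section~\ref{S:3} we show that the level sets of $u$ are thick at all small
scales. Section~\ref{S:4} contains the separation theorem, and Section~\ref{S:5}
the proofs of Theorems~\ref{T:1.1}--\ref{T:1.3}. The stopping time lemma, which
concerns measures only, is proved in the Appendix.

\section{Pathwise Formulation}\label{S:2}

We write $\|S\|=\|S\|_{C^4([0,1])}$ and, given $\Xi\ge1$, we put
$\vartheta(r)=\Xi\,r^{1/4}$.

\begin{definition}\label{D:2.1}
A measurable function $u:U\to[0,1]$ is a \emph{$\Xi$-solution} if there are a
linear map $S\mapsto M_S$ from $C^4([0,1])$ to $L^1_{\rm loc}(\R^N)$ and a
measurable function $H\ge0$ on $\R^d$ with the following properties.
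\begin{enumerate}
\item[(1)] $M_S(t,x)=0$ if $t\le0$ or $x\notin\cO$, and $M_S(t,x)=M_S(T,x)$ if
$t\ge T$.
\item[(2)] For all $t,t'\in\R$, $x,x_0\in\R^d$ and $r>0$,
\[
|M_S(t,x)-M_S(t',x)|\le\|S\|H(x)|t-t'|^{1/3},\qquad
r^{1/3-d}\int_{|x-x_0|<r}H\,dx\le\vartheta(r).
\]
\item[(3)] If $S$ is convex, then $D_S:=\dv\qq_S(u)-\po_tM_S\le0$ in
$\mathcal D'(U)$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{P:2.1}
Let $u$ be an entropy solution of \eqref{e1.1}. There is a random variable
$\Xi\ge1$, with $\bbE\,\Xi^q\le C(q,D,U)$ for all $q<\infty$, such that $u$ is
almost surely a $\Xi$-solution. In the deterministic case one can take $\Xi=1$.
\end{proposition}

\begin{proof}
For $S\in C^2([0,1])$, possibly complex valued, and $(t,x)\in[0,T]\times\cO$, let
\[
\widetilde M_S(t,x)=\sum_{k\ge1}\int_0^tg_k(x,u)S'(u)\,d\beta_k
+\frac12\int_0^tG^2(x,u)S''(u)\,ds .
\]
We take a version which is jointly measurable and continuous in $t$
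\cite[Ch.~IV]{Pr}. Let $e_n(\xi)=e^{in\xi}$, $n\in\Z$, and let $H_n(x)$ be the
$\frac13$-H\"older seminorm of $\widetilde M_{e_n}(\cdot,x)$. By \eqref{e1.2}, the
Burkholder--Davis--Gundy inequality and Kolmogorov's criterion,
\[
\|H_n(x)\|_{L^q(\Omega)}\le C_q(1+|n|)^2,\qquad x\in\cO,\ q<\infty .
\]
Fix a bounded linear extension from $C^4([0,1])$ to the $2\pi$-periodic $C^4$
functions. It gives an expansion $S=\sum_n\widehat S_ne_n$, convergent in $C^2$,
with $|\widehat S_n|\le C(1+|n|)^{-4}\|S\|$. Put
\[
M_S=\sum_n\widehat S_n\widetilde M_{e_n},\qquad H=C\sum_n(1+|n|)^{-4}H_n .
\]
Then $H\in L^q(\Omega\times\cO)$ for all $q<\infty$. We redefine $M_S$ and $H$ as
zero on the null set where $H=\infty$, put $H=0$ outside $\cO$, and extend $M_S$
according to (1). By H\"older's inequality, (2) holds with
$\Xi=1+C\|H\|_{L^{12d}(\cO)}$, because $\frac13-\frac1{12}=\frac14$.

For each fixed $S$ we have $M_S=\widetilde M_S$ a.e.\ in $\Omega\times U$. By the
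stochastic Fubini theorem and an integration by parts in $t$, \eqref{e1.4} reads
$\langle D_S,\psi\rangle\le0$. Almost surely this holds for all $(S,\psi)$ in a
countable dense family of pairs with $S$ convex and $\psi\ge0$. By (2),
$\langle D_S,\psi\rangle$ is continuous in $(S,\psi)\in C^4\times C^1$, and (3)
follows.
\end{proof}

\emph{In the rest of this section and in Sections~\ref{S:3} and~\ref{S:4}, $u$ is
a fixed $\Xi$-solution.} The positive constants $c,C$ depend only on $d$,
$\alpha$, $C_0$, $\|\Abf\|_{C^2}$ and $U$, and in particular not on $\Xi$. The
exponents $\gamma,\gamma_0,\gamma_1$ depend only on $d$ and $\alpha$. We fix a
smooth probability density $\varphi$ supported in the unit ball of $\R^N$, and
write $\varphi_\rho=\rho^{-N}\varphi(\cdot/\rho)$ and $f^\rho=f*\varphi_\rho$.

If $\psi$ is supported in a ball of radius $r$ with centre $(t_0,x_0)$, we may
replace $M_S(t,x)$ by $M_S(t,x)-M_S(t_0,x)$ in $\langle\po_tM_S,\psi\rangle$.
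Hence
\begin{equation}\label{e2.1}
|\langle\po_tM_S,\psi\rangle|\le C\|S\|\,\|\nabla\psi\|_\infty\,r^N\vartheta(r).
\end{equation}

\begin{lemma}\label{L:2.1}
For $S\in C^4([0,1])$, the distribution $\mu_S=\dv(\one_U\qq_S(u))-\po_tM_S$ is a
Radon measure on $\R^N$, and
\[
|\mu_S|(B(z,r))\le C\|S\|\,r^d\qquad\text{for all }z\in\R^N,\ 0<r\le\Xi^{-4}.
\]
\end{lemma}

\begin{proof}
Every $S$ is the difference of two convex functions of norm at most $C\|S\|$, so
we may assume that $S$ is convex. Let $\kappa_n(s)=\min\{(ns-1)_+,1\}$ and
\[
\chi_n(t,x)=\kappa_n(t)\,\kappa_n(T-t)\,\kappa_n(\dist(x,\R^d\setminus\cO)).
\]
Since $\cO$ is Lipschitz, a subsequence of $|\nabla\chi_n|\,dz$ converges weakly to
a measure $\varpi$ with $\varpi(B(z,r))\le Cr^d$. By (1) and (2),
$\chi_n\po_tM_S\to\po_tM_S$ in $\mathcal D'(\R^N)$. Consequently
\[
\mu_S=\lim_n\big(\chi_nD_S+\qq_S(u)\cdot\nabla\chi_n\big)\le C\|S\|\varpi .
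\]
Thus $C\|S\|\varpi-\mu_S$ is a non-negative measure. Test it against $\psi\ge0$
supported in $B(z,2r)$, with $\psi=1$ on $B(z,r)$ and $|\nabla\psi|\le C/r$. By
\eqref{e2.1}, $|\langle\mu_S,\psi\rangle|\le C\|S\|r^d(1+\vartheta(r))$, and
$\vartheta(r)\le1$ for $r\le\Xi^{-4}$.
\end{proof}

\section{Averaging and Thickness of the Level Sets}\label{S:3}

In this section and the next, $I\subset[0,1]$ is an interval on which
\eqref{e1.3} holds. We fix $\zeta\in C_c^\infty(B_1)$ with $0\le\zeta\le1$ and
$\zeta=1$ on $B_{1/2}$, and we put $s_0=\alpha/100$. By a \emph{step on}
$[\xi',\xi'']$ we mean a smooth non-decreasing function $\Theta$ which vanishes for
$\xi\le\xi'$, equals $1$ for $\xi\ge\xi''$, and satisfies
$|\Theta^{(i)}|\le C(\xi''-\xi')^{-i}$ for $i\le4$.

\begin{lemma}\label{L:3.1}
Let $[a,a+h]\subset I$, let $\Theta$ be a step on $[a+h/2,a+h]$, and let
$B(z,r)\subset U$. Put $\tilde u=u(z+r\,\cdot)$ and $m=|\{\tilde u>a\}\cap B_1|$.
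Then
\[
\|\zeta\,\Theta(\tilde u)\|_{H^{s_0}(\R^N)}^2\le Ch^{-7}\big(m+\vartheta(r)\big).
\]
\end{lemma}

\begin{proof}
\emph{Step 1:} We rescale, keep the notation $u,M_S,D_S,H$, and write
$\vartheta=\vartheta(r)$. Then (3) holds in $B_1$, and the H\"older bound in (2)
holds with $\int_{|x|<1}H\le\vartheta$. After subtracting a function of $x$ we may
assume that $M_S(0,x)=0$.

The convex function $S_0(\xi)=h^{-3}(\xi-a)_+^5$ satisfies $\|S_0\|\le Ch^{-3}$,
and $S_0''\ge1$ for $\xi\ge a+h/2$. Since $\qq_{S_0}(u)=0$ where $u\le a$,
\begin{equation}\label{e3.1}
\int\zeta\,d|D_{S_0}|=\int\big(\qq_{S_0}(u)\cdot\nabla\zeta-M_{S_0}\po_t\zeta\big)
\le Ch^{-3}(m+\vartheta).
\end{equation}

\emph{Step 2:} Let $R\ge1$ be a dyadic number and $\Delta_R$ the Littlewood--Paley
projection on the frequencies $R/2\le|k|\le2R$. Put
\[
n=\lceil R^{1/24}\rceil,\qquad \delta=\frac h{2n},\qquad
\xi_i=a+\frac h2+i\delta,\qquad\bb_i=\bb(\xi_i),\qquad 0\le i\le n .
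\]
Multiplying $\Theta'$ by a partition of unity, we write $\Theta=\sum_i\Theta_i$,
where $\Theta_i(0)=0$, $\Theta_i'\ge0$ is supported in
$[\xi_i-\delta,\xi_i+\delta]\cap[a+h/2,a+h]$, $\Theta_i\le C/n$, and
$|\Theta_i^{(l)}|\le C\delta^{-l}$ for $l\le4$. Then
\[
\qq_{\Theta_i}=\bb_i\Theta_i+\mathbf r_i,\qquad|\mathbf r_i|\le C\delta\,\Theta_i .
\]
The functions $g_i=\zeta\Theta_i(u)$ add up to $g=\zeta\Theta(u)$ and satisfy
\begin{equation}\label{e3.2}
\bb_i\cdot\nabla g_i=\lambda_i+\po_t(\zeta M_{\Theta_i})-\dv(\zeta\,\mathbf r_i(u)),
\end{equation}
where
$\lambda_i=\zeta D_{\Theta_i}+\nabla\zeta\cdot\qq_{\Theta_i}(u)-M_{\Theta_i}\po_t\zeta$.
Both functions $C\delta^{-2}S_0\pm\Theta_i$ are convex, so that
$|D_{\Theta_i}|\le C\delta^{-2}|D_{S_0}|$. By \eqref{e3.1}, $\lambda_i$ is a measure
of mass at most $C\delta^{-5}(m+\vartheta)$. A translation by $s$ in time changes
$\zeta M_{\Theta_i}$ by at most $C\delta^{-4}\vartheta|s|^{1/3}$ in $L^1$, and the
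kernel of $\Delta_R\po_t$ has zero integral in $t$. Hence
$\|\Delta_R\po_t(\zeta M_{\Theta_i})\|_1\le CR^{2/3}\delta^{-4}\vartheta$. As there
are at most $1/\delta$ indices $i$, \eqref{e3.2} gives
\begin{equation}\label{e3.3}
\sum_i\|\Delta_R(\bb_i\cdot\nabla g_i)\|_1
\le C\big(\delta^{-6}R^{2/3}+\delta R\big)(m+\vartheta).
\end{equation}

\emph{Step 3:} Let $\tau=\delta^{-1/2}R^{-1}$ and
$\bar g_i=\tau^{-1}\int_0^\tau g_i(\cdot-s\bb_i)\,ds$. The function
$\Delta_R\sum_i(g_i-\bar g_i)$ is bounded by $C$, and its $L^1$ norm is at most
$\tau$ times the left side of \eqref{e3.3}. Therefore
\[
\Big\|\Delta_R\sum_i(g_i-\bar g_i)\Big\|_2^2
\le C\big(\delta^{-7}R^{-1/3}+\delta^{1/2}\big)(m+\vartheta)
\le Ch^{-7}R^{-1/48}(m+\vartheta).
\]
For $|k|\ge R/2$ and $e=k/|k|$, the Fourier multiplier of $g_i\mapsto\bar g_i$ has
modulus at most $\min\{1,4\delta^{1/2}/|\bb_i\cdot e|\}$. Since $\bb$ is Lipschitz,
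\eqref{e1.3} shows that for $\theta\ge\delta$ at most $C\theta^\alpha/\delta$
indices satisfy $|\bb_i\cdot e|\le\theta$. Summing over $\theta=2^l\delta^{1/2}$,
$l\ge0$, we find that the squared moduli of the multipliers add up to at most
$C\delta^{\alpha/2-1}$. Moreover $\sum_i\|g_i\|_2^2\le Cm/n$. By the
Cauchy--Schwarz inequality and Plancherel's theorem,
\[
\Big\|\Delta_R\sum_i\bar g_i\Big\|_2^2\le C\delta^{\alpha/2-1}\frac mn
\le Ch^{-1}R^{-\alpha/48}m .
\]
Thus $\|\Delta_Rg\|_2^2\le Ch^{-7}R^{-\alpha/48}(m+\vartheta)$. We conclude by
summing over $R$, using $2s_0<\alpha/48$ and $\|g\|_2^2\le m$.
\end{proof}

In the next lemma the De~Giorgi iteration is run on balls shrinking to a point, so
that the contribution of the noise decreases along the iteration.

\begin{lemma}[Thickness]\label{L:3.2}
There are $c_1>0$ and $\gamma_0$ with the following property. Suppose that
$[a,a+2h]\subset I$, $B(z,r)\subset U$, $\vartheta(r)\le c_1h^{\gamma_0}$ and
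$u^+(z)>a+2h$. Then:
\begin{enumerate}
\item[(i)] $|\{u>a+h\}\cap B(z,r)|\ge c_1h^{\gamma_0}r^N$;
\item[(ii)] for every $0<\rho\le c_1h^{\gamma_0}r$ there is $z'\in B(z,r/2)$ with
$(\one_{\{u>a\}})^\rho(z')\ge3/4$.
\end{enumerate}
The symmetric statements hold for $u^-$ and the sublevel sets.
\end{lemma}

\begin{proof}
For $n\ge0$ let $r_n=2^{-n}r$, $h_n=h/((n+1)(n+2))$, $a_0=a+h$ and
$a_{n+1}=a_n+h_n$, so that $a_n\uparrow a+2h$. Put
$m_n=r_n^{-N}|\{u>a_n\}\cap B(z,r_n)|$, and define $\chi>0$ by
$1+\chi=N/(N-2s_0)$. Lemma~\ref{L:3.1} and the embedding
$H^{s_0}\subset L^{2(1+\chi)}$ give
\[
m_{n+1}\le C\Big(h_n^{-7}\big(m_n+2^{-n/4}\vartheta(r)\big)\Big)^{1+\chi}.
\]
If $\vartheta(r)\le b$ and $m_n\le2^{-n/4}b$, it follows that
\[
m_{n+1}\le Ch^{-7(1+\chi)}b^\chi\,\big[(n+2)^{14(1+\chi)}2^{-n\chi/4}\big]\,2^{-n/4}b .
\]
The bracket is bounded in $n$. Take $b=ch^{7(1+\chi)/\chi}$ with $c$ small, and
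assume that $\vartheta(r)\le b$. If $m_0\le b$, then by induction
$m_n\le2^{-n/4}b$ for all $n$. So $\{u>a+2h\}$ has density zero at $z$, contrary to
the hypothesis. Hence $m_0>b$, which proves (i).

Next let $g=\zeta\Theta(\tilde u)$ be as in Lemma~\ref{L:3.1}, and let
$Z=\{\tilde u>a+h\}\cap B_{1/2}$. We have $g=1$ on $Z$ and
$g\le\one_{\{\tilde u>a\}}$. By the first part, applied with $r/2$, we have
$|Z|\ge2^{-N}b$. On the other hand,
\[
\|g-g^{\rho/r}\|_2^2\le C(\rho/r)^{2s_0}h^{-7},
\]
which is less than $2^{-N}b/16$ if $\rho/r\le c_1h^{\gamma_0}$ with $c_1$ small and
$\gamma_0$ large. Then $g^{\rho/r}\ge3/4$ at some point of $Z$, which proves (ii).

Finally, $1-u$ is a $\Xi$-solution for the flux $-\Abf(1-\cdot)$. This gives the
symmetric statements.
\end{proof}

\section{Separation of the Level Sets}\label{S:4}

This section is the core of the paper. We write $\Per(E)=|D\one_E|(\R^N)$.

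\begin{theorem}\label{T:4.1}
Let $[a,a+\ve]\subset I$. There is a set $E\subset U$ such that, up to null sets,
\[
\{u\ge a+\ve\}\subset E\subset\{u>a\},\qquad\text{and}\qquad
\Per(E)\le C\,\Xi^4\ve^{-\gamma}.
\]
\end{theorem}

We shall use the following decomposition, which is proved in the Appendix. Dyadic
cubes are half-open, and $\ell(Q)$ is the side of $Q$.

\begin{proposition}\label{P:4.1}
Let $K,\Lambda\ge1$ and $\eta,\sigma\in(0,\frac14]$. Let $\mm$ be an
$\R^{2N}$-valued Radon measure on $\R^N$ whose total variation $\nu=|\mm|$
satisfies $\nu(B(z,r))\le\Lambda r^d$ for all $z$ and all $r\le r_*$. Let $Q_0$ be
a dyadic cube with $CK\ell(Q_0)\le r_*$. Then there are a family $\cT$ of dyadic
subcubes of $Q_0$, sets $R(Q)\subset Q$, and vectors $\cc_Q\in\R^{2N}$ with
$|\cc_Q|\le1$, for $Q\in\cT$, such that:
\begin{enumerate}
\item[(i)] the sets $R(Q)$ are disjoint and cover $Q_0$ up to a null set;
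\item[(ii)] $\displaystyle\sum_{Q\in\cT}\big(\ell(Q)^d+\Per(R(Q))\big)
\le C\Big(\frac{K\Lambda}{\eta\sigma}\Big)^{3N}\ell(Q_0)^d$;
\item[(iii)] if $P\subsetneq Q$ is a dyadic cube which meets $R(Q)$, and
$\rho=\eta\ell(P)$, then
\begin{equation}\label{e4.1}
|\mm^\rho(y)-\cc_Q\,\nu^\rho(y)|\le\frac\sigma\rho
\qquad\text{whenever }\dist(y,P)\le K\ell(P).
\end{equation}
\end{enumerate}
Here $C$ depends only on $N$ and $\varphi$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{T:4.1}]
Let $h=\ve/10$ and
\[
F_1=\{z\in U:u^+(z)\ge a+\ve\},\qquad F_0=\{z\in U:u^-(z)\le a\}.
\]
We look for a set containing almost all of $F_1$ and almost none of $F_0$.

\medskip
\centerline{\em \#1. A basis of characteristic directions.}
\medskip

Let $\theta_0=(h/C_0)^{1/\alpha}$. By \eqref{e1.3}, for each unit vector $e$ there
is $\xi\in[a+4h,a+6h]$ with $|\bb(\xi)\cdot e|>\theta_0$. So we can choose
successively $N$ points of this interval such that each vector $\bb(\xi)$ is at
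distance at least $\theta_0$ from the span of the preceding ones. Label them
$\xi_1<\dots<\xi_N$ and put $\bb_j=\bb(\xi_j)$. Then
$|\det(\bb_1,\dots,\bb_N)|\ge\theta_0^N$ and $\xi_{j+1}-\xi_j\ge c\theta_0$. With
$L=C\theta_0^{-N}\ge1$, every $y\in\R^N$ can be written as
\begin{equation}\label{e4.2}
y=\sum_jy_j\bb_j,\qquad\sum_j|y_j|\le L|y| .
\end{equation}

We now fix the parameters, in the order in which they are written:
\begin{equation}\label{e4.3}
K=CL,\quad \kappa=\frac cL,\quad \eta=c\,h^{\gamma_0}\kappa,\quad
\delta=\frac{c\,\eta}L,\quad\Lambda=C\delta^{-4},\quad
\sigma=\frac{c\,\eta^2}{L^2\Lambda}.
\end{equation}
Each $C$ is sufficiently large and each $c$ is sufficiently small. Each parameter
is a constant times a power of $\ve$.

Let $\Theta_j$ be a step on $[\xi_j-\delta,\xi_j+\delta]$, and put
$f_j=\one_U\Theta_j(u)$ and $\mu_j=\mu_{\Theta_j}$. These $N$ intervals are disjoint
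and lie in $(a+3h,a+7h)$, so
\begin{equation}\label{e4.4}
\one_{\{u>a+7h\}}\le f_N\le\dots\le f_1\le\one_U-\one_{\{u<a+3h\}} .
\end{equation}
By Lemma~\ref{L:2.1}, the measure $\mm=(\mu_1,\dots,\mu_N,D\one_U)$ satisfies the
hypothesis of Proposition~\ref{P:4.1} with $r_*=\Xi^{-4}$. Let $\ell_0$ be the
largest power of $2$ such that
\[
CK\ell_0\le\Xi^{-4},\qquad \vartheta(\ell_0)\le\min\{\delta^5,c_1h^{\gamma_0}\}.
\]
Then $\ell_0\ge c\,\ve^{\gamma_1}\Xi^{-4}$. We have
$|\qq_{\Theta_j}-\bb_j\Theta_j|\le C\delta$ and $\|\Theta_j\|\le C\delta^{-4}$.
Mollifying the definition of $\mu_j$ and using \eqref{e2.1}, we obtain
\begin{equation}\label{e4.5}
|\bb_j\cdot\nabla f_j^\rho-\mu_j^\rho|
\le\frac C\rho\big(\delta+\delta^{-4}\vartheta(\rho)\big)\le\frac{C\delta}\rho
\qquad\text{in }\R^N,\quad\text{for }\rho\le\ell_0 .
\end{equation}

Cover $U$ by at most $C\ell_0^{-N}$ dyadic cubes of side $\ell_0$, and apply
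Proposition~\ref{P:4.1} to each of them. Fix one of the resulting cubes $Q$, and
write $\cc_Q=(m_1,\dots,m_N,\nn)$ with $\nn\in\R^N$. Let $P\subsetneq Q$ be a dyadic
cube of side $\ell$ which meets $R(Q)$, and let $\rho=\eta\ell$. By \eqref{e4.1} and
\eqref{e4.5}, on the convex set $P^*=\{\dist(\cdot,P)\le K\ell\}$ we have
\begin{equation}\label{e4.6}
|\bb_j\cdot\nabla f_j^\rho-m_j\nu^\rho|\le\frac{C(\delta+\sigma)}\rho,\qquad
|\nabla\one_U^\rho-\nn\,\nu^\rho|\le\frac\sigma\rho .
\end{equation}
Moreover, suppose that $B(z,\ell)\subset U$. Lemma~\ref{L:3.2}\,(ii), applied with
$r=\kappa\ell$ on the intervals $[a+7h,a+9h]$ and $[a+h,a+3h]$, and \eqref{e4.4}
show that
\begin{equation}\label{e4.7}
\begin{aligned}
z\in F_1&\ \Longrightarrow\ \min_jf_j^\rho(z')\ge\tfrac34
&&\text{for some }z'\in B(z,\kappa\ell/2),\\
z\in F_0&\ \Longrightarrow\ \max_jf_j^\rho(z')\le\tfrac14
&&\text{for some }z'\in B(z,\kappa\ell/2).
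\end{aligned}
\end{equation}

We claim that there is $E_Q\subset Q$ such that, up to null sets,
\begin{equation}\label{e4.8}
F_1\cap R(Q)\subset E_Q,\qquad F_0\cap R(Q)\cap E_Q=\emptyset,\qquad
\Per(E_Q)\le CL\,\ell(Q)^d .
\end{equation}
If $Q\cap U=\emptyset$ we take $E_Q=\emptyset$. Two cases remain.

\medskip
\centerline{\em \#2. Interior cubes: a Lipschitz graph.}
\medskip

Suppose that $Q\subset U$ and $\dist(Q,\po U)>\ell(Q)$. Choose $s_j\in\{-1,1\}$ with
$s_jm_j\ge0$, and let $e$ be the unit vector in the direction of
$\sum_js_j\bb_j$. The coordinates of $e$ in the basis $(s_j\bb_j)$ are at least
$(N\|\bb\|_\infty)^{-1}$. By \eqref{e4.2} and the choice of $\kappa$, every vector
in $B(e,2\kappa)$ has non-negative coordinates in this basis. Consider the open cone
\[
\Gamma=\big\{y\ne0:\ \big|y/|y|-e\big|<\kappa\big\}.
\]
We show that
\begin{equation}\label{e4.9}
z_0-z_1\notin\Gamma\qquad\text{for all }z_1\in F_1\cap R(Q),\ z_0\in F_0\cap R(Q).
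\end{equation}

Assume that $z_0-z_1\in\Gamma$. Let $P$ be the dyadic cube containing $z_1$ whose
side satisfies $2\sqrt N\ell\le|z_0-z_1|<4\sqrt N\ell$. Then $\ell\le\ell(Q)/2$, so
\eqref{e4.6} holds, and \eqref{e4.7} provides points $z_1'$ and $z_0'$. The vector
$(z_0'-z_1')/|z_0-z_1|$ belongs to $B(e,2\kappa)$. Therefore
\[
z_0'-z_1'=\sum_jy_js_j\bb_j,\qquad y_j\ge0,\qquad\sum_jy_j\le CL\ell .
\]
Put $p_N=z_1'$ and $p_{j-1}=p_j+y_js_j\bb_j$, so that $p_0=z_0'$. All these points
lie in $P^*$, by the choice of $K$. Since $s_jm_j\nu^\rho\ge0$, integrating
\eqref{e4.6} from $p_j$ to $p_{j-1}$ gives
\[
f_j^\rho(p_{j-1})\ge f_j^\rho(p_j)-Cy_j(\delta+\sigma)/\rho .
\]
For $j\ge2$ we also have $f_{j-1}^\rho(p_{j-1})\ge f_j^\rho(p_{j-1})$, by
\eqref{e4.4}. Combining these inequalities and using \eqref{e4.3}, we get
\[
\frac14\ge f_1^\rho(z_0')\ge f_N^\rho(z_1')-\frac{CL(\delta+\sigma)}\eta\ge\frac12 .
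\]
This contradiction proves \eqref{e4.9}.

Let $V=(F_1\cap R(Q))+\Gamma$. If $V$ is not empty, it is the strict epigraph, in the
direction $e$, of a function with Lipschitz constant at most $C/\kappa$. Its closure
contains $F_1\cap R(Q)$, and by \eqref{e4.9} $V$ does not meet $F_0\cap R(Q)$. So
$E_Q=V\cap Q$ satisfies \eqref{e4.8}.

\medskip
\centerline{\em \#3. Cubes near the boundary.}
\medskip

Suppose that $\dist(Q,\po U)\le\ell(Q)$. We show that $R(Q)$ cannot meet both $F_0$
and $F_1$. Then \eqref{e4.8} holds with $E_Q=Q$ or with $E_Q=\emptyset$.

Let $z\in R(Q)\cap(F_0\cup F_1)$. Let $P$ be the dyadic cube containing $z$ with
$4\sqrt N\ell\le\dist(z,\po U)<8\sqrt N\ell$. Since
$\dist(z,\po U)\le(1+\sqrt N)\ell(Q)$, we have $\ell\le\ell(Q)/2$. So \eqref{e4.6}
holds, and \eqref{e4.7} provides a point $z'$, at which $\one_U^\rho(z')=1$. As $U$
is a Lipschitz domain and $\eta$ is small, there is $z''$ with $|z''-z|\le C\ell$ and
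$B(z'',\rho)\cap U=\emptyset$. Thus $\one_U^\rho(z'')=0$.

Integrate the second inequality in \eqref{e4.6} from $z'$ to $z''$, using
$\nu^\rho\le C\Lambda/\rho$. This gives $1\le C(|\nn|\Lambda+\sigma)/\eta$, and hence
$|\nn|\ge c\eta/\Lambda$. Let $j$ be the first index at which $|\bb_j\cdot\nn|$ is
largest. By \eqref{e4.2} with $y=\nn$, we have $|\bb_j\cdot\nn|\ge|\nn|/L$. The number
\[
\theta=\frac{m_j}{\bb_j\cdot\nn}
\]
thus satisfies $|\theta|\le CL\Lambda/\eta$. \emph{It depends on $Q$ but not on $z$.}

Write $z''-z'=s\bb_j+y$ with $y\cdot\nn=0$. Then $|s|+|y|\le CL\ell$, and
$\bar z=z'+s\bb_j$ lies in $P^*$. Integrating the second inequality in \eqref{e4.6}
from $z''$ to $\bar z=z''-y$, we find
\[
0\le f_j^\rho(\bar z)\le\one_U^\rho(\bar z)\le CL\sigma/\eta .
\]
By the definition of $\theta$, the terms in $\nu^\rho$ cancel in the following
combination of the two inequalities \eqref{e4.6}:
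\[
\big|\bb_j\cdot\nabla(f_j^\rho-\theta\one_U^\rho)\big|
\le C\big(\delta+(1+|\theta|)\sigma\big)/\rho\qquad\text{on }P^* .
\]
We integrate it from $\bar z$ to $z'$ and use \eqref{e4.3}, to obtain
\[
|f_j^\rho(z')-\theta|\le\frac{CL}\eta\big(\delta+(1+|\theta|)\sigma\big)\le\frac18 .
\]
By \eqref{e4.7}, $\theta\ge5/8$ if $z\in F_1$, and $\theta\le3/8$ if $z\in F_0$. Only
one of these can occur for a given $Q$, as asserted.

\medskip
\centerline{\em \#4. Conclusion.}
\medskip

Let $E=U\cap\bigcup_Q(E_Q\cap R(Q))$. By \eqref{e4.8} and
Proposition~\ref{P:4.1}\,(i), $E$ has the required inclusions. The perimeter is
subadditive under countable unions and under intersections. Hence
Proposition~\ref{P:4.1}\,(ii) gives
\[
\Per(E)\le\Per(U)+C\ell_0^{-N}\,L\Big(\frac{K\Lambda}{\eta\sigma}\Big)^{3N}\ell_0^d
\le C\,\Xi^4\ve^{-\gamma}.\qedhere
\]
\end{proof}

\section{Factorization, Strong Traces and the Structure of Shocks}\label{S:5}

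By Proposition~\ref{P:2.1}, it suffices to treat a $\Xi$-solution $u$ and to prove the
bounds with $\cK=C\,\Xi^4$.

\subsection{The factorization}\label{SS:5.1}

\begin{proof}[Proof of Theorem~\ref{T:1.1}]
For $n\ge1$ and $1\le i\le2^n$, let $E_{n,i}$ be the set given by Theorem~\ref{T:4.1}
for the interval $[(i-1)2^{-n},i2^{-n}]$. Put $v_0=0$ and
$v_n=2^{-n}\sum_i\one_{E_{n,i}}$. Almost everywhere on
$\{l2^{-n}\le u<(l+1)2^{-n}\}$, the integer $2^nv_n$ equals $l$ or $l+1$. Thus
$|u-v_n|\le2^{-n}$ a.e.\ in $U$. The functions $d_n=2^n(v_n-v_{n-1})$ vanish outside
$U$, take their values a.e.\ in $\{-3,\dots,3\}$, and satisfy
\begin{equation}\label{e5.1}
u=\sum_{n\ge1}2^{-n}d_n\quad\text{a.e.\ in }U,\qquad
|Dd_n|(\R^N)\le C\,\Xi^4\,2^{n(\gamma+1)} .
\end{equation}

We encode these digits in a single function. We may assume that $\gamma\ge1$. Let
$p=\gamma+2$, $\lambda_n=2^{-np}$ and
\[
w=\sum_{n\ge1}\lambda_nd_n .
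\]
Then $|w|\le1$, and $|Dw|(\R^N)\le C\,\Xi^4$ by \eqref{e5.1}. Let $X$ be the compact
set of all sums $\sum_n\lambda_ni_n$ with $i_n\in\{-3,\dots,3\}$, and define
\[
F\Big(\sum_n\lambda_ni_n\Big)=\sum_n2^{-n}i_n .
\]
Suppose that two sequences of digits first differ at the index $n$. Since
$\lambda_{l+1}\le\lambda_l/8$, the corresponding points of $X$ are at distance at least
$\lambda_n/7$, while the values assigned to them differ by at most $12\cdot2^{-n}$. So
$F$ is well defined and $\frac1p$-H\"older on $X$, with $F(0)=0$. We extend it to a
bounded function on $\R$ with the same H\"older seminorm. By \eqref{e5.1}, $u=F(w)$.
\end{proof}

\subsection{Traces and shocks}\label{SS:5.2}

\begin{proof}[Proof of Theorem~\ref{T:1.2}]
The facts on $BV$ functions used below are in \cite[Ch.~3]{AFP}.

\emph{Step 1:} Mollifying $F$ at the scale $c\ve^p$ gives $F_\ve$ with
$|F-F_\ve|\le\ve$ and $|F_\ve'|\le C\ve^{1-p}$. Then $v=F_\ve(w)$ satisfies (i). Since
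$|F(y)-F(y')|^p\le C|y-y'|$, along any curve $V_p(u)$ is at most $C$ times the
essential variation of $w$. So (ii) follows from the slicing and translation
inequalities for $w$. In a Lipschitz chart of $\po\cO$, the map
$(s,t,x)\mapsto(t,\Psi(s,x))$ is a bi-Lipschitz homeomorphism between open subsets of
$\R^N$. Such maps preserve $BV$, and slicing in the variable $s$ gives \eqref{e1.6}.

\emph{Step 2:} Lemma~\ref{L:3.2}\,(i) has the following consequence. Given
$0\le a<a'\le1$, there are $b,r_1>0$ such that
\begin{equation}\label{e5.2}
u^+(z)>a',\quad B(z,r)\subset U,\quad r\le r_1
\quad\Longrightarrow\quad|\{u>a\}\cap B(z,r)|\ge br^N,
\end{equation}
and symmetrically for $u^-$. If $z_n\to z\in U$ and $u^+(z_n)>a'$, then by
\eqref{e5.2} the set $\{u>a\}$ has positive lower density at $z$, so that
$u^+(z)\ge a$. Thus $u^+$ is upper semicontinuous, and likewise $u^-$ is lower
semicontinuous. As $u^-\le u^+$, both are continuous at each point where they agree.

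\emph{Step 3:} Wherever $w$ has an approximate limit, so does $u$. Hence $J$ is
contained in the approximate discontinuity set of $w$. By the Federer--Vol'pert
theorem this set is countably $\cH^d$-rectifiable, and $\cH^d$-almost all of its points
are jump points of $w$. Let $z$ be a jump point, with one-sided values $w_1$ and $w_2$.
Then $u(z+r\,\cdot)$ converges in $L^1_{\rm loc}$ to a function equal to $F(w_1)$ and
$F(w_2)$ on the two sides of a hyperplane, and these two values are $u^\pm(z)$. By (3)
of Definition~\ref{D:2.1} and \eqref{e2.1}, the limit $\bar u$ satisfies
$\dv\qq_S(\bar u)\le0$ for all convex $S$. If $u^+(z)-u^-(z)\ge\ve$, then
$|w_1-w_2|\ge c\ve^p$, and \eqref{e1.7} follows from the bound on $|Dw|$. This proves
(iv).

\emph{Step 4:} For $\cH^d$-a.e.\ $z_0\in\po U$ the inner trace $w^\tau(z_0)$ exists.
With $u^\tau=F(w^\tau)$ we get
\[
\lim_{r\to0}r^{-N}\int_{U\cap B(z_0,r)}|u-u^\tau(z_0)|\,dz=0 .
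\]
Let $z_n\in U$ converge to $z_0$ non-tangentially, that is, with $|z_n-z_0|/r_n$
bounded, where $r_n=\dist(z_n,\po U)$. The mean of $|u-u^\tau(z_0)|$ over $B(z_n,r_n)$
tends to zero, and \eqref{e5.2} and its symmetric version give
$u^\pm(z_n)\to u^\tau(z_0)$. Finally, since $\Psi$ is bi-Lipschitz and
$\Psi(0,\cdot)=\mathrm{id}$, both $\dist(\Psi(s,x),\po\cO)$ and $|\Psi(s,x)-x|$ are
comparable to $s$. So the curves $s\mapsto(t,\Psi(s,x))$ are non-tangential, and (iii)
is proved.
\end{proof}

\subsection{The necessary and sufficient condition}\label{SS:5.3}

\begin{proof}[Proof of Theorem~\ref{T:1.3}]
Assume (a). If a Wronskian vanishes identically on an interval, the functions are
linearly dependent on some subinterval \cite{Bo}. Hence
$\det(\bb,\bb',\dots,\bb^{(d)})\ne0$ on a dense open subset of $[0,1]$. On a compact
interval where this determinant does not vanish, \eqref{e1.3} holds with $\alpha=1/d$
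\cite[\S2.3]{Si}. So every interval contains a subinterval on which the flux is
non-degenerate.

Applying Theorem~\ref{T:4.1} on such subintervals, we obtain sets $E_{n,i}$ with the
same inclusions as in Subsection~\ref{SS:5.1}. Now $|Dd_n|(\R^N)\le C_n\Xi^4$, where the
constants $C_n$ depend only on $\Abf$ and $U$. Choose $0<\lambda_1\le1/8$ and
$0<\lambda_{n+1}\le\lambda_n/8$ with $\sum_n\lambda_nC_n<\infty$. The same construction
gives $w\in BV(\R^N)$ and a continuous $F$ with $u=F(w)$, which is (b). Property
\eqref{e5.2} also holds, by Lemma~\ref{L:3.2} applied on a subinterval of $(a,a')$.
Steps 2--4 above then give the last assertion of the theorem.

That (b) implies (c) follows by approximating $F$ uniformly on $[-1,1]$ by Lipschitz
functions.

Suppose that (a) fails, so that $e\cdot\bb=0$ on an interval $[\xi_0,\xi_1]$ with
$\xi_0<\xi_1$ and $e\ne0$. Let $B\subset\R$ be a Borel set such that both $B$ and its
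complement have positive measure in every interval, and put
$u(z)=\xi_0+(\xi_1-\xi_0)\one_B(e\cdot z)$. Since $e\cdot\qq_S(u)$ is constant, we have
$\dv\qq_S(u)=0$ for all $S$. So $u$ is an entropy solution of the deterministic
equation, and it is not in $BV(U)$. If $\|u-v\|_\infty<(\xi_1-\xi_0)/3$, then $u$ is a
Lipschitz function of $v$, and so $v\notin BV(U)$. Thus (c) fails.
\end{proof}

\appendix
\section{On a stopping time decomposition for measures}\label{S:A}

Here we prove Proposition~\ref{P:4.1}. The constants depend only on $N$ and
$\varphi$. A cube of side $2^{-k}$ is said to be of generation $k$, and $k(Q)$ denotes
the generation of $Q$.

We use the $3^N$ shifted dyadic systems
\[
\big\{2^{-k}\big([0,1)^N+l+(-1)^k\iota/3\big):\ k\in\Z,\ l\in\Z^N\big\},
\qquad\iota\in\{0,1,2\}^N .
\]
Each of them is a nested sequence of partitions, and every ball of radius $r$ lies in a
cube of side at most $Cr$ from one of them. Hence there is an integer $n_1\ge1$, with
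$2^{n_1}\le CK$, such that to each dyadic cube $Q$ we can assign a cube $G(Q)$ from one
of the systems with
\[
G(Q)\supset\{\dist(\cdot,Q)\le2K\ell(Q)\},\qquad\ell(G(Q))=2^{n_1}\ell(Q).
\]

\begin{proof}[Proof of Proposition~\ref{P:4.1}]
\emph{Step 1:} (Construction). Put $\cc_Q=\mm(G(Q))/\nu(G(Q))$, with $0/0=0$. Call a
dyadic cube $P\subsetneq Q$ \emph{bad for $Q$} if \eqref{e4.1} fails for $P$. The
\emph{successors} of $Q$ are the maximal cubes which are bad for $Q$. Let $\cT$ be the
smallest family which contains $Q_0$ and the successors of each of its members. Let
$R(Q)$ be $Q$ minus the union of its successors.

Then (iii) holds, and the sets $R(Q)$, $Q\in\cT$, are disjoint. It suffices to prove
that
\begin{equation}\label{eA.1}
\sum_{P\in\cT\setminus\{Q_0\}}\ell(P)^d
\le C\Big(\frac{K\Lambda}{\eta\sigma}\Big)^{3N}\ell(Q_0)^d .
\end{equation}
Indeed, $\Per(R(Q))$ is at most the sum of the perimeters of $Q$ and of its successors,
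so \eqref{eA.1} gives (ii). It also gives $\sum_{\cT}|P|<\infty$. Hence almost every
point lies in only finitely many cubes of $\cT$, and (i) follows.

\emph{Step 2:} (Each successor produces a martingale jump). For each system $\iota$,
let $X_k^\iota(z)=\mm(W)/\nu(W)$, where $W$ is the cube of generation $k$ in that system
which contains $z$. This is a martingale with respect to $\nu$, and it is bounded by
$1$.

Let $P$ be a successor of $Q$, let $\rho=\eta\ell(P)$, and let $y_P$ be a point at which
\eqref{e4.1} fails. Fix an integer $n_2$ such that $2^{-n_2}$ is comparable to
$c\eta\sigma/\Lambda$, with $c$ small. Consider the cubes $W$ of generation $k(P)+n_2$,
in the system $\iota$ of $G(Q)$, which meet $B(y_P,\rho)$. They are contained in
$B(y_P,2\rho)\subset G(Q)$. Replacing $\varphi_\rho(y_P-\cdot)$ on each $W$ by its value
at the centre changes $(\mm-\cc_Q\nu)^\rho(y_P)$ by at most
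$C\rho^{-N-1}\ell(W)\Lambda\rho^d\le\sigma/(2\rho)$. Therefore
\[
\sum_W|\mm(W)-\cc_Q\nu(W)|\ge c\sigma\rho^d .
\]
Let $\lambda=c'\sigma/\Lambda$ with $c'$ small. The cubes with
$|\mm(W)-\cc_Q\nu(W)|\le\lambda\nu(W)$ contribute at most half of the right side. Let
$Z_P$ be the union of the others. Then
\begin{equation}\label{eA.2}
\nu(Z_P)\ge c\sigma\eta^d\ell(P)^d,\qquad
\big|X^\iota_{k(P)+n_2}-X^\iota_{k(Q)-n_1}\big|>\lambda\quad\text{on }Z_P .
\end{equation}
Let $I_P$ be the interval of integers $[k(Q)-n_1,\,k(P)+n_2]$, and let
$n=\max\{n_1,n_2\}$.

\emph{Step 3:} (Bounded overlap). Fix $z\in\R^N$ and $k\in\Z$. We claim that at most
$CnK^{2N}$ cubes $P\in\cT\setminus\{Q_0\}$ satisfy $z\in Z_P$ and $k\in I_P$.

If $z\in Z_P$, then $\dist(z,P')\le2K\ell(P')$ for every dyadic cube $P'\supset P$. In
each generation, at most $CK^N$ dyadic cubes $P'$ satisfy this inequality.

First, a given $Q$ has at most $CK^N$ successors $P$ with $z\in Z_P$. Indeed, let $P$
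and $P'$ be two of them, and suppose that $\ell(P')\le\ell(P)/4$. Then
\[
\dist(y_P,P')\le2\eta\ell(P)+2K\ell(P')\le K\ell(P).
\]
So the point $y_P$ shows that the ancestor of $P'$ of side $\ell(P)$ is bad for $Q$,
which contradicts the maximality of $P'$. Thus these successors belong to two
consecutive generations.

Second, we count the possible $Q$. The condition $k\in I_P$ implies $k(Q)\le k+n$ and
$k(P)\ge k-n$. There are at most $CnK^N$ possibilities with $k(Q)\ge k-n$. If
$k(Q)<k-n$, let $P'$ be the ancestor of $P$ of generation $k-n-1$. Then
$P\subsetneq P'\subset Q$, so $Q$ is the smallest member of $\cT$ containing $P'$.
There are at most $CK^N$ choices of $P'$, and hence of $Q$. The claim follows.

\emph{Step 4:} (Summation). Let $V^\iota$ be the union of the cubes of generation
$k_0=k(Q_0)-n_1$, in the system $\iota$, which meet $Q_0$. It contains all the cubes
$G(Q)$, $Q\in\cT$, from that system, and $\nu(V^\iota)\le C\Lambda K^d\ell(Q_0)^d$. For
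$z\in V^\iota$, let $\mathcal N^\iota(z)$ be the supremum of the number of pairwise
disjoint intervals $[k,k']$, $k\ge k_0$, with $|X^\iota_{k'}(z)-X^\iota_k(z)|>\lambda$.
Put $\mathcal N^\iota=0$ outside $V^\iota$.

Divide $[-1,1]$ into $C/\lambda$ intervals of length $c\lambda$. During each jump
counted by $\mathcal N^\iota$, some component of $X^\iota$ crosses one of them, upwards
or downwards. By Doob's upcrossing inequality, the integral over $V^\iota$ of the number
of crossings of one such interval is at most $C\lambda^{-1}\nu(V^\iota)$. Hence
\[
\int\mathcal N^\iota\,d\nu\le C\lambda^{-2}\Lambda K^d\ell(Q_0)^d .
\]
A finite family of intervals which covers no point more than $m$ times splits into $m$
families of disjoint intervals. By Step~3 and \eqref{eA.2}, it follows that
$\sum_P\one_{Z_P}\le CnK^{2N}\sum_\iota\mathcal N^\iota$. Integrating against $\nu$ and
using \eqref{eA.2} again, we arrive at
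\[
\sigma\eta^d\sum_P\ell(P)^d\le CnK^{2N+d}\,\Lambda^3\sigma^{-2}\,\ell(Q_0)^d .
\]
Since $n\le CK\Lambda/(\eta\sigma)$ and $N\ge2$, this proves \eqref{eA.1}.
\end{proof}

\end{document}
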